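\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}

\title[Cohomological dimension of locally symmetric varieties]{The cohomological dimension of\\ locally symmetric varieties and\\ sheaves of Jacobi forms}
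\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every arithmetic quotient of a Hermitian symmetric domain, of dimension~$n$ and rational rank~$r$, has coherent cohomological dimension~$n-r$. This is the coherent counterpart of a theorem of Borel and Serre, and it extends the automatic convergence of formal Fourier--Jacobi series to higher cohomology. The main step is a vanishing theorem for sheaves of Jacobi forms that is uniform in the index and in the level. Hecke correspondences then reduce the problem to topology.
\end{abstract}

\maketitle

\section{Introduction}

The cohomological dimension of arithmetic groups was determined by Borel and Serre~\cite{BS}. Let $G$ be a connected semisimple group over~$\QQ$ of rational rank~$r$, whose symmetric space~$\DD$ is a Hermitian domain of complex dimension~$n$. Their theorem says that a torsion-free arithmetic subgroup $\Gamma\subset G(\RR)^+$ has cohomological dimension~$2n-r$. The quotient $X=\Gamma\backslash\DD$ is a quasi-projective variety~\cite{BB}. It therefore also has a \emph{coherent cohomological dimension}~$\cd(X)$, the largest~$i$ such that $H^i(X,\cF)\ne0$ for some algebraic coherent sheaf~$\cF$.

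The Hodge--de Rham spectral sequence leads to $\cd(X)\ge n-r$, and the question is whether equality holds. Topology alone cannot decide this, as Serre's example of a Stein surface that is not affine shows~\cite[Chapter~VI]{Har}. Looijenga raised the same question for moduli spaces of curves, see~\cite{Mon,FP}.

For locally symmetric varieties, the question has an automorphic meaning. By formal duality, the inequality $\cd(X)\le n-2$ says that formal sections of vector bundles along the boundary are algebraic, and in particular that symmetric formal Fourier--Jacobi series converge. Such convergence statements go back to Aoki~\cite{Aoki} and Ibukiyama--Poor--Yuen~\cite{IPY}, and were proved for Siegel modular forms of arbitrary genus by Bruinier and Raum~\cite{BR1,BR2}. Fan~\cite{Fan} proved $\cd(X)\le n-2$ for Siegel modular varieties of genus at least~$2$. These results concern the two highest degrees. We treat all degrees and all groups, and prove the following theorem in Section~\ref{ssec:proof}.

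\begin{theorem}\label{thm:main}
For every~$G$ as above and every arithmetic subgroup $\Gamma\subset G(\RR)^+$, we have
\[
  \cd(\Gamma\backslash\DD)=n-r.
\]
\end{theorem}

For example, the answer is $pq-r$ for a Hermitian form of signature~$(p,q)$ and Witt index~$r$ over an imaginary quadratic field. It is $dg(g+1)/2-g$ for Hilbert--Siegel varieties of genus~$g$ over a field of degree~$d$, and~$24$ for the exceptional modular variety of dimension~$27$ and rank~$3$.

\begin{corollary}\label{cor:formal}
Let $\Gamma$ be neat and $r\ge1$. Let $Y$ be a smooth projective compactification of~$X$, and $\widehat Y$ its formal completion along $Y\setminus X$. For every vector bundle~$\cF$ on~$Y$, the map
\[
  H^j(Y,\cF)\longrightarrow H^j(\widehat Y,\widehat\cF)
\]
is bijective for $j<r-1$ and injective for $j=r-1$. The statement is false with $r$ in place of~$r-1$.
\end{corollary}

\begin{remark}
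Our results concern algebraic sheaves over~$\CC$. We make no claim about analytic sheaves on~$X$ or about positive characteristic.
\end{remark}

Aoki and Bruinier--Raum bound spaces of formal series by observing that a leading Fourier--Jacobi coefficient vanishes to high order at the cusps. We apply their filtration to sheaves on the Baily--Borel compactification, and iterate it. The graded pieces are sheaves of Jacobi forms on boundary strata in which prescribed Fourier--Jacobi coefficients vanish. We isolate a class of such conditions that is stable under passage to the next stratum (Definition~\ref{def:sheaves}). Each passage costs one cohomological degree and lowers the rational rank by one, which accounts for the number~$r$. The outcome is Theorem~\ref{thm:vanishing}, a vanishing theorem that holds uniformly in the index and in the level.

Together with a theorem of Totaro~\cite{Tot}, it bounds the growth of the cohomology of~$X$ above degree~$n-r$. It remains to show that this cohomology is zero. As in the work of Ogus~\cite{Ogus} on subvarieties of projective space, we use that the top cohomology is governed by a $\cD$-module. Hecke correspondences force this module to contain a flat vector bundle, to which the theorem of Borel and Serre applies.

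\section{Preliminaries}

Coherent cohomological dimension is invariant under finite surjective maps of normal complex varieties, by pushforward and trace. It is additive in products, by the K\"unneth formula. We may thus assume that $G$ is adjoint and $\QQ$-simple, and it suffices to treat one neat arithmetic group~$\Gamma_0$. If $r=0$, then $X$ is projective, so we assume $r\ge1$. We fix a $\Gamma_0$-stable lattice $\Lambda\subset\Lie G$. A star denotes the Baily--Borel compactification, and $e(z)=\exp(2\pi iz)$.

\subsection{Boundary components and indices}
We recall the structure theory from \cite{BB} and \cite[Chapter~III]{AMRT}. By a \emph{component} we mean a rational boundary component of~$\DD$, or $\DD$ itself. Write $F'\le F$ if $F'$ lies in the closure of~$F$, and $F'\prec F$ if $F'$ is maximal among the components $F'\le F$ different from~$F$. Every maximal chain has the form $F_r\prec\dots\prec F_0=\DD$, and we call~$a$ the \emph{depth} of~$F_a$. There are finitely many chains modulo~$\Gamma_0$.

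A component~$F$ of depth~$a$ is the symmetric domain of an adjoint quotient~$G_F$ of its stabilizer~$P_F$. This quotient has rational rank~$r-a$. Let $W_F$ be the unipotent radical of~$P_F$, and $U_F$ its center, viewed as a $\QQ$-vector space. There is an open homogeneous self-adjoint cone $C_F\subset U_F(\RR)$, and there are maps
\[
  \pi_F\colon\DD\longrightarrow F,\qquad \Phi_F\colon\DD\longrightarrow C_F,
\]
whose joint fibers are the orbits of~$W_F(\RR)$. For $F'\le F$, the subscript~$F'/F$ denotes the same objects for~$F'$ as a component of~$F$. We have an inclusion $U_F\subseteq U_{F'}$ and a surjection $U_{F'}\to U_{F'/F}$, which maps $C_{F'}$ onto~$C_{F'/F}$.

The cones~$C_F$ with $F\ge F'$ are the rational faces of~$C_{F'}$, and they form a projective geometry. In particular:
\begin{equation}\label{eq:join}
\parbox{0.85\textwidth}{if $F'\le F_1,F_2\prec F$ and $F_1\ne F_2$, then there is $F_3\ge F'$ with $F_3\prec F_1$ and $F_3\prec F_2$.}
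\end{equation}

\begin{definition}
An \emph{index} at~$F$ is a rational linear form~$T$ on~$U_F$ that is positive on $\ov{C_F}\setminus\{0\}$. An \emph{extension} of~$T$ is an index~$T'$ at some $F'\le F$ that restricts to~$T$. We then write $T\subseteq T'$ and say that $T'$ contains~$T$. The extension is \emph{simple} if $F'\prec F$.
\end{definition}

The only index at~$\DD$ is~$0$. For the symplectic group, an index of depth~$a$ is a positive definite $a\times a$ matrix, and a simple extension adds one row and one column.

Let $T$ be an index at~$F$, and let $T'$ be any rational linear form on~$U_{F'}$ that restricts to~$T$. Its \emph{Schur complement} is the linear form on~$U_{F'/F}$ with
\begin{equation}\label{eq:schur}
  (T'/T)(y)=\min\bigl\{T'(y') : y'\in\ov{C_{F'}},\ y'\mapsto y\bigr\}
  \qquad\text{for } y\in\ov{C_{F'/F}}.
\end{equation}
It is obtained by completing the square in the Peirce decomposition of the Jordan algebra~$U_{F'}$, see~\cite[Chapter~VI]{FK}. It is rational, and it is an index if and only if $T'$ is one. The forms~$T'$ with given~$T$ and~$T'/T$ lie in one orbit of~$W_F$, and for suitably normalized Jordan determinants $\det T'=\det T\cdot\det(T'/T)$. By~\eqref{eq:schur}, Schur complements can be formed in stages and commute with restriction to faces.

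Let $\Lambda_F\subset\Lie G_F$ be the image of $\Lambda\cap\Lie P_F$. For an extension $T'\ne T$ put
\begin{align*}
  \nu(T'/T)&=\min\bigl\{(T'/T)(u) : u\in\Lambda_F\cap C_{F'/F}\bigr\},\\
  \mu(T'/T)&=\min\bigl\{\nu(T_1/T) : T_1\subseteq T' \text{ a simple extension of } T\bigr\},
\end{align*}
and set $\nu(T/T)=0$.

\begin{lemma}\label{la:reduction}
Let $T\subseteq T'$ be indices at $F$ and~$F'\ne F$.
\begin{enumerate}
\item[(i)] If $T\subseteq T_1\subseteq T'$, then $\nu(T'/T_1)\le\nu(T'/T)$.
\item[(ii)] Suppose that $T\subseteq T_1$ and $T_1\subseteq T'$ are simple. Then $\nu(T'/T_1)\le\nu(T_2/T)$ for every simple extension $T_2\subseteq T'$ of~$T$ different from~$T_1$. Moreover,
\[
  \mu(T'/T)^2\le A\,\nu(T_1/T)\,\nu(T'/T_1),
\]
where $A\ge1$ depends only on $\Gamma_0$ and~$\Lambda$.
\item[(iii)] For every $C\ge1$ there is a normal subgroup $\Gamma_C\subseteq\Gamma_0$ of finite index, independent of $T$ and~$T'$, with the following property. If $T_1\subseteq T'$ is a simple extension of~$T$ with $\nu(T_1/T)\le C\mu(T'/T)$, and if $\gamma\in\Gamma_C$ fixes~$T$ and satisfies $\gamma T_1\subseteq T'$, then $\gamma T_1=T_1$.
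\item[(iv)] Fix $y_0\in C_{F'/F}$ and an arithmetic group~$\Delta$ of automorphisms of this cone. Then $\nu(T'/T)\asymp\min_{\gamma\in\Delta}(T'/T)(\gamma y_0)$ as $T'$ varies.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F_1$ and $F_2$ be the components of $T_1$ and~$T_2$. The projection $U_{F'/F}\to U_{F'/F_1}$ respects the lattices and the open cones. Hence (i) follows from~\eqref{eq:schur}. In~(ii), it maps a lattice point of~$C_{F_2/F}$ to a nonzero lattice point of~$\ov{C_{F'/F_1}}$. This point is interior, because $F'\prec F_1$ leaves no nonzero proper rational face. This gives the first inequality.

Write $S=T'/T$ and $U=U_{F'/F}$. Since the dual cone is homogeneous with compact stabilizers, there are Euclidean norms $\|\cdot\|_S$ on~$U(\RR)$, equivariant under the automorphisms of the cone, with $\|u\|_S\asymp S(u)$ on the closed cone. By reduction theory~\cite[II.4]{AMRT}, after translating by~$\Gamma_0$ we have
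\[
  \|u\|_S\asymp\sum_{i\le j}\sqrt{s_is_j}\,|u_{ij}|,
  \qquad 0<s_1\ll s_2\ll\dots\ll s_b,
\]
for one of finitely many rational Peirce decompositions $U=\bigoplus_{i\le j}U_{ij}$. Each~$U_{ii}$ is spanned by a minimal rational face, and all have the same Jordan rank~$d$. Therefore
\[
  \mu(S)\asymp s_1\asymp\min_{0\ne u\in\Lambda_F\cap U}\|u\|_S,
  \qquad \nu(S)\asymp s_b,
  \qquad \det S\asymp(s_1\cdots s_b)^d.
\]
For the middle relation, note that $u_{bb}\ne0$ for every point~$u$ of the open cone. The same observation proves~(iv). In the situation of~(ii) we have $b=2$, and
\[
  \mu(S)^2\ll(\det S)^{1/d}
  \asymp\bigl(\det(T_1/T)\det(T'/T_1)\bigr)^{1/d}
  \asymp\nu(T_1/T)\,\nu(T'/T_1).
\]

For~(iii), let $\Gamma_C$ be the kernel of the action on $\Lambda/\ell\Lambda$, and choose $u\in\Lambda_F\cap C_{F_1/F}$ with $S(u)=\nu(T_1/T)$. Then $S(\gamma u)=S(u)$. If $\gamma T_1\ne T_1$, then $u$ and $\gamma u$ lie in different faces, so $\gamma u-u$ is a nonzero element of $\ell\Lambda_F\cap U$. Thus $\ell\mu(S)\ll\|\gamma u-u\|_S\ll C\mu(S)$, which fails for large~$\ell$.
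\end{proof}

\subsection{Unitary flat bundles}
Let $Y$ be a smooth projective variety of dimension~$d$, and $\partial\subset Y$ a simple normal crossing divisor. For a unitary flat bundle~$\cU$ on $Y\setminus\partial$, let $\ov\cU$ be Deligne's extension~\cite{Del}, whose residues have eigenvalues in~$[0,1)$. The following form of Kodaira vanishing is well known.

\begin{lemma}\label{la:kodaira}
There is a very ample line bundle~$H$ on~$Y$ such that for all~$\cU$ and all $t\ge1$
\[
  H^i(Y,\ov\cU\otimes H^t)=0\ \text{ for } i>0,
  \qquad
  H^i(Y,\ov\cU\otimes H^{-t})=0\ \text{ for } i<d.
\]
In particular, every~$\ov\cU$ is $(d+1)$-regular in the sense of Castelnuovo--Mumford.
\end{lemma}

\begin{proof}
The sheaf $K_Y\otimes\ov\cU{}^\vee$ consists of the locally square integrable $\cU^\vee$-valued $d$-forms. The sheaf $K_Y(\partial)\otimes\ov\cU$ consists of the $\cU$-valued $d$-forms that are locally square integrable against~$|s_\partial|^{2\epsilon}$, where $s_\partial$ defines~$\partial$ and $\epsilon>0$ is small. By the $L^2$-estimates of~\cite{Dem}, neither has higher cohomology after twisting by an ample line bundle. Choose~$H$ such that $H\otimes K_Y(\partial)^{-1}$ is ample, and use Serre duality for the second claim.
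\end{proof}

The next lemma turns a bound on cohomological dimension into a statement that is uniform in~$\cU$.

\begin{lemma}\label{la:uniform}
Assume that $\cd(Y\setminus\partial)\le d-s$. Let $\pi\colon Y\to Y^*$ be a morphism of projective varieties, $E$ an effective divisor with support~$\partial$ such that $-E$ is $\pi$-ample, and $\ov\cE$ a vector bundle on~$Y$. For every~$m$ there is $m'\ge m$ such that
\[
  H^j\bigl(Y^*,\pi_*(\ov\cE\otimes\ov\cU(-m'E))\bigr)
  \longrightarrow
  H^j\bigl(Y^*,\pi_*(\ov\cE\otimes\ov\cU(-mE))\bigr)
\]
is zero for all $j<s$ and all~$\cU$.
\end{lemma}

\begin{proof}
By Lemma~\ref{la:kodaira}, each~$\ov\cU$ has a left resolution whose $p$-th term is a sum of copies of~$H^{-t_p}$, with $t_p$ independent of~$\cU$, see~\cite[Section~3]{Ara}. Relative Serre vanishing thus shows that $\ov\cE\otimes\ov\cU(-mE)$ has no higher direct images once $m$ exceeds a bound independent of~$\cU$. We may enlarge~$m$, and so we may compute on~$Y$.

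Put $q=d-s$, and choose an exact sequence of vector bundles
\[
  0\longrightarrow Z\longrightarrow P_q\longrightarrow\dots\longrightarrow P_0\longrightarrow\ov\cE(-mE)\longrightarrow0
\]
in which each~$P_p$ is a sum of negative powers of~$H$. Its class in $\operatorname{Ext}^{q+1}(\ov\cE(-mE),Z)$ vanishes on $Y\setminus\partial$. Hence it vanishes in $\operatorname{Ext}^{q+1}(\ov\cE(-m'E),Z)$ for some~$m'$. Equivalently, the inclusion $\ov\cE(-m'E)\to\ov\cE(-mE)$ factors through the complex~$P_\bullet$ in the derived category. The map in question therefore factors through the $j$-th hypercohomology of $P_\bullet\otimes\ov\cU$. This group is zero, since $H^{j+p}(Y,P_p\otimes\ov\cU)=0$ for $j+p<s+q=d$.
\end{proof}

\section{Sheaves of Jacobi forms}

Throughout this section we fix a weight $k\in\ZZ$, and $\Gamma$ is an arbitrary subgroup of finite index in~$\Gamma_0$. Sheaves on Baily--Borel compactifications are sheaves of complex vector spaces for the analytic topology. We do not require them, or the maps between them, to be linear over the structure sheaf.

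\subsection{Fourier--Jacobi expansions}
Let $\Gamma_F\subseteq\Gamma$ be the centralizer of~$U_F$, and $X_F=\Gamma_F\backslash F$. Since $\Gamma$ is neat, $\Gamma_F$ is the stabilizer of every index at~$F$, and the kernel of its action on~$F$ is $\Gamma\cap W_F$.

Given an index~$T$ at~$F$ and an open set $O\subseteq F$, consider the holomorphic sections~$f$ of~$K_\DD^k$ on~$\pi_F^{-1}(O)$ that are invariant under $\Gamma\cap W_F$ and satisfy $u^*f=e(T(u))f$ for $u\in U_F(\RR)$. They are the sections of a vector bundle of theta functions on~$F$, which descends to a bundle~$\cV_T$ on~$X_F$. Its global sections are the Jacobi forms of index~$T$, without a condition at infinity. It is nonzero exactly if $T$ is \emph{integral}, that is, $T(\Gamma\cap U_F)\subseteq\ZZ$.

Equip~$K_\DD^k$ with an invariant metric. The mean of~$|f|^2$ over the orbit $\{\pi_F=x,\ \Phi_F=y\}$ has the form
\[
  \delta(y)\,e^{-4\pi T(y)}\,\|f\|^2(x),
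\]
where $\delta$ is a fixed power of the determinant. This defines a Hermitian metric on~$\cV_T$. The theta decomposition takes the following form, compare~\cite{Sat}.

\begin{lemma}\label{la:theta}
The curvature of~$\cV_T$ is $\theta_F\cdot\mathrm{id}$ for an invariant $(1,1)$-form~$\theta_F$ on~$F$ that depends on neither $T$ nor~$\Gamma$.
\end{lemma}

\begin{proof}
By the Stone--von Neumann theorem, the square integrable functions on $(\Gamma\cap W_F)\backslash W_F(\RR)$ with central character~$e(T)$ form a finite multiple of the Schr\"odinger representation. A point $x\in F$ determines a complex structure on $(W_F/U_F)(\RR)$, and holomorphy along the fiber over~$x$ singles out the corresponding vacuum line. Hence, on~$F$, the bundle~$\cV_T$ is the tensor product of a constant Hermitian multiplicity space and a homogeneous line bundle. The isotropy algebra of~$x$ acts on the latter through its character on~$K_\DD^k$ and half of its complex trace on $(W_F/U_F)(\RR)$. Neither involves $T$ or~$\Gamma$.
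\end{proof}

Let $x\in F'\le F$, and let $\Gamma_{F,x}\subseteq\Gamma_F$ be its stabilizer. It acts trivially on~$F'$ and through an arithmetic group on~$C_{F'/F}$. Fix $y_0\in\Lambda_F\cap C_{F'/F}$. By~\cite[III.6]{AMRT}, a basis of neighborhoods of~$x$ in~$X_F^*$ meets~$X_F$ in the quotients by~$\Gamma_{F,x}$ of the sets
\begin{equation}\label{eq:nbhd}
  \bigl\{\tau\in F : \pi_{F'/F}(\tau)\in O,\ \Phi_{F'/F}(\tau)\in\Gamma_{F,x}(ty_0+C_{F'/F})\bigr\},
\end{equation}
where $O\subset F'$ is a small neighborhood of~$x$ and $t$ is large.

A section~$f$ of~$\cV_T$ on such a set is invariant under $\Gamma\cap U_{F'}$. It thus has an expansion $f=\sum f_{T'}$ over the integral linear forms~$T'$ on~$U_{F'}$ that restrict to~$T$. If $T'$ is an index, then $f_{T'}$ is a section of~$\cV_{T'}$ on~$O$. In general, we define $\|f_{T'}\|$ by the same formula as before. The mean of~$\|f\|^2$ over $\{\pi_{F'/F}=x',\ \Phi_{F'/F}=y\}$ equals
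\begin{equation}\label{eq:parseval}
  c(y)\sum_{T'\bmod\Gamma\cap W_F}\|f_{T'}\|^2(x')\,e^{-4\pi(T'/T)(y)},
\end{equation}
where $c(y)$ is a positive multiple of a power of~$\det y$. To see this, apply Parseval's identity for~$U_{F'}$ and unfold the sum over each orbit of $\Gamma\cap W_F$. Along~$W_F(\RR)$, the function $T'\circ\Phi_{F'}$ is the sum of $T\circ\Phi_F+(T'/T)(y)$ and a translate of a positive definite quadratic form that depends only on $T$ and~$y$. The resulting Gaussian integral is independent of~$T'$.

The Schur complements in~\eqref{eq:parseval} lie in a lattice, and each occurs a bounded number of times.

\begin{lemma}\label{la:stalk}
Let $(f_{T'})$ be a $\Gamma_{F,x}$-invariant family of sections of the bundles~$\cV_{T'}$ on a common neighborhood of~$x$, where $T'$ runs through the extensions of~$T$ at~$F'$. It is the expansion of a section of~$\cV_T$ near~$x$ if and only if, for some constant~$B$ and on some neighborhood of~$x$,
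\[
  \|f_{T'}\|\le B\,e^{B\nu(T'/T)}\qquad\text{for all } T'.
\]
\end{lemma}

\begin{proof}
For the expansion of a section, formula~\eqref{eq:parseval} at a large multiple of~$y_0$ gives this bound with $(T'/T)(y_0)$ in place of~$\nu(T'/T)$. The left hand side is invariant under~$\Gamma_{F,x}$, so Lemma~\ref{la:reduction}(iv) applies. Conversely, $\nu(T'/T)\le(T'/T)(y_0)$ shows that \eqref{eq:parseval} converges for $y\in ty_0+C_{F'/F}$ if $t$ is large. The series then converges locally uniformly on~\eqref{eq:nbhd}.
\end{proof}

\begin{definition}\label{def:sheaves}
Let $\cB$ be a $\Gamma_F$-stable set of simple extensions of~$T$. Let $\cS(T,\cB)$ be the sheaf on~$X_F^*$ of those sections of~$\cV_T$ whose expansion at every boundary point is supported on indices that contain no element of~$\cB$.

For $N>0$, let $\cB_N$ be the set of all simple extensions~$T_1$ with $\nu(T_1/T)\le N$, and put $\cS_N(T)=\cS(T,\cB_N)$. We say that $\cB$ has \emph{type~$(N,C)$} if $\cB_N\subseteq\cB\subseteq\cB_{CN}$.
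\end{definition}

The expansions at boundary points near~$x$ arise by grouping terms of the expansion at~$x$. To describe the stalk at~$x$, it therefore suffices to impose the condition at~$x$. The set~$\cB$ may contain indices that are not integral, which allows us to keep it unchanged when we shrink~$\Gamma$.

\begin{lemma}\label{la:exact}
Assume that $\cB$ has type~$(N,C)$ and that $\Gamma\subseteq\Gamma_C$. Let $T_1\in\cB_{CN}\setminus\cB$ be an index at~$F_1$, and $\iota\colon X_{F_1}^*\to X_F^*$ the natural finite map. Let $\cB_1$ be the set of simple extensions of~$T_1$ that contain an element of~$\cB$. Then $\cB_1$ has type $(N/(AC),AC^2)$, and $f\mapsto f_{T_1}$ yields an exact sequence
\[
  0\longrightarrow\cS(T,\cB\cup\Gamma_FT_1)\longrightarrow\cS(T,\cB)\longrightarrow\iota_*\cS(T_1,\cB_1)\longrightarrow0.
\]
\end{lemma}

\begin{proof}
Let $T'$ be a simple extension of~$T_1$. We use both inequalities of Lemma~\ref{la:reduction}(ii). If $T'\in\cB_1$, the first one gives $\nu(T'/T_1)\le CN$. If $\nu(T'/T_1)\le N/(AC)$, the second one gives $\mu(T'/T)\le N$, and so $T'\in\cB_1$. This determines the type.

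By~\eqref{eq:join}, an arbitrary extension of~$T_1$ contains an element of~$\cB$ if and only if it contains an element of~$\cB_1$. Hence the map is well-defined, and its kernel is as stated.

We check surjectivity at a point~$x$. The points of~$\iota^{-1}(x)$ correspond to the $\Gamma_{F,x}$-orbits of those $T_1'\in\Gamma_FT_1$ whose component has~$x$ in its closure. A germ on the right therefore amounts to a collection of families $(f_{T'})_{T'\supseteq T_1'}$, one for each such~$T_1'$, which $\Gamma_{F,x}$ permutes. Every~$T'$ that occurs satisfies $\mu(T'/T)>N$. By Lemma~\ref{la:reduction}(iii), it contains only one element of~$\Gamma_FT_1$. The families thus have disjoint supports, and their union is a $\Gamma_{F,x}$-invariant family. Lemmas~\ref{la:stalk} and~\ref{la:reduction}(i) give
\[
  \|f_{T'}\|\le B\,e^{B\nu(T'/T_1')}\le B\,e^{B\nu(T'/T)}.
\]
By Lemma~\ref{la:stalk} again, the union is the expansion of a germ of~$\cS(T,\cB)$, which is the desired preimage.
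\end{proof}

\subsection{A vanishing theorem}
We prove Theorem~\ref{thm:main} by induction on~$r$. \emph{From now on we assume that it holds for all groups of rational rank less than~$r$.}

\begin{lemma}\label{la:zero-map}
For every $N>0$ there is $N'\ge N$ with the following property. For all~$\Gamma$ and all indices~$T$ at a component~$F$ of depth $a\ge1$, the map
\[
  H^j\bigl(X_F^*,\cS_{N'}(T)\bigr)\longrightarrow H^j\bigl(X_F^*,\cS_N(T)\bigr)
\]
is zero for $j<r-a$.
\end{lemma}

\begin{proof}
There are finitely many components modulo~$\Gamma_0$, so we may fix~$F$, with $a<r$. Let $Z$ be the variety~$X_F$ for the group~$\Gamma_0$. By the induction hypothesis, $\cd(Z)=\dim Z-(r-a)$. Choose a smooth projective toroidal compactification $\pi\colon Y\to Z^*$ with simple normal crossing boundary, and a divisor~$E$ as in Lemma~\ref{la:uniform}, see~\cite[IV.2]{AMRT}. We push all sheaves forward along the finite map $X_F^*\to Z^*$. Let $\cV$ be the pushforward of~$\cV_T$ to~$Z$. Write $\cV\{m\}$ for the sheaf on~$Z^*$ of sections of~$\cV$ whose norm is locally~$O(|s_E|^m)$.

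On each cone of the fan of~$Y$, the function $-\log|s_E|$ agrees up to a bounded error with a linear function of~$\Phi_{F'/F}$ that is positive on the rays. A form~$T'/T$ is an index exactly if it is positive on all rays in~$\ov{C_{F'/F}}$. In that case its minimum on their primitive generators is comparable to~$\mu(T'/T)$, by the proof of Lemma~\ref{la:reduction}. Hence \eqref{eq:parseval} shows that
\[
  \cS_N(T)\subseteq\cV\{m\}\ \text{ for } N\ge N(m),
  \qquad
  \cV\{m\}\subseteq\cS_N(T)\ \text{ for } m\ge m(N),
\]
with thresholds independent of $T$ and~$\Gamma$. It thus suffices to prove the analogous claim for the sheaves~$\cV\{m\}$.

Fix one nonzero bundle $\cE=\cV_{T_0}$ on~$Z$. By Lemma~\ref{la:theta}, the bundle $\cU=\cE^\vee\otimes\cV$ is unitary flat. Since $\cV$ is an orthogonal direct summand of $\cE\otimes\cU$, we may replace it by the latter. Near a boundary point of~$Y$, the form~$\theta_F$ has a potential that is a combination of logarithms of determinants of~$\Phi_{F'/F}$, up to a bounded function. So $\cE$ is locally unitary flat after its metric is rescaled by a factor of logarithmic growth, and Deligne's construction extends it to a vector bundle~$\ov\cE$ on~$Y$. The sheaves $(\cE\otimes\cU)\{m\}$ and $\pi_*(\ov\cE\otimes\ov\cU(-mE))$ contain one another up to a shift of~$m$ that is independent of~$\cU$. Now apply Lemma~\ref{la:uniform} with $s=r-a$.
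\end{proof}

\begin{theorem}\label{thm:vanishing}
For every $C\ge1$ there is $N_0$ such that the following holds for all~$\Gamma$, all indices~$T$ at a component~$F$ of depth~$a$, and all~$\cB$ of type~$(N,C)$ with $N\ge N_0$.
\begin{enumerate}
\item[(i)] We have $H^j\bigl(X_F^*,\cS_N(T)/\cS(T,\cB)\bigr)=0$ for $j<r-a-1$.
\item[(ii)] If $a\ge1$, then $H^j\bigl(X_F^*,\cS(T,\cB)\bigr)=0$ for $j<r-a$.
\end{enumerate}
\end{theorem}

\begin{proof}
We use descending induction on~$a$, for all~$C$ simultaneously. Both claims are empty for $a=r$. Assume that (ii) holds in depth~$a+1$.

For~(i), we may replace~$\Gamma$ by $\Gamma\cap\Gamma_C$, since the original cohomology is recovered by taking invariants under a finite group. By Lemma~\ref{la:reduction}(iv) and the remark after~\eqref{eq:parseval}, the set~$\cB_{CN}$ contains finitely many $\Gamma_F$-orbits of integral indices. Adjoin those in $\cB\setminus\cB_N$ to~$\cB_N$, one at a time. All intermediate sets have type~$(N,C)$, and the last one defines the sheaf~$\cS(T,\cB)$. By Lemma~\ref{la:exact}, the quotient in~(i) has a finite filtration with graded pieces $\iota_*\cS(T_1,\cB_1)$, where $T_1$ has depth~$a+1$ and $\cB_1$ has type $(N/(AC),AC^2)$. For large~$N$, these have no cohomology below degree $r-a-1$.

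For~(ii), let $N_1$ be the threshold in~(i) for $C=2$. For $N\ge N_1$, choose numbers $N=N_l\ge\dots\ge N_1$ with successive ratios at most~$2$, and consider
\[
  \cS(T,\cB)\subseteq\cS_{N_l}(T)\subseteq\dots\subseteq\cS_{N_1}(T).
\]
If $N$ is large, then (i) shows that each inclusion is injective on~$H^j$ for $j<r-a$. By Lemma~\ref{la:zero-map}, their composite is zero on~$H^j$ once $N$ exceeds a bound independent of $T$ and~$\Gamma$. This proves~(ii).
\end{proof}

\section{Cohomological dimension}

In this section $X=\Gamma_0\backslash\DD$ and $r\ge2$. We first deduce a growth estimate from Theorem~\ref{thm:vanishing}, and then show that it forces vanishing.

\subsection{Growth of cohomology}
We use the following theorem of Totaro~\cite[Sections~6 and~7]{Tot}. Let $D$ be a projective scheme over~$\CC$, with an ample line bundle~$H$ and a line bundle~$M$. Suppose that for every coherent sheaf~$\cF$ we have $H^i(D,\cF\otimes M^m)=0$ for $i>q$ and all large~$m$. Then there is an integer~$B$ such that $H^i(D,H^{-t}\otimes M^m)=0$ for all $i>q$, $t\ge1$, and $m\ge Bt$.

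\begin{lemma}\label{la:growth}
There is a positive power~$L$ of~$K_X$ such that $\dim H^i(X,L^{-t})=O(t^n)$ for $t\ge1$ and $i>n-r$.
\end{lemma}

\begin{proof}
We use a variant of Voronoi's perfect cone decomposition. In each cone~$\ov{C_F}$, take the closed convex hull of the points of $\Lambda\cap C_{F_1}$, where $F\le F_1\prec\DD$. By the estimate for~$\mu$ in the proof of Lemma~\ref{la:reduction}, it is comparable to the hull of all nonzero lattice points of~$\ov{C_F}$. By \cite[II.5 and IV.2]{AMRT}, the cones over the faces of these hulls form an admissible projective fan. Its polarization function~$\phi$ equals~$1$ on the boundary of the hulls.

Let $\pi\colon Y\to X^*$ be the associated toroidal compactification. It is projective and locally toric, and so it has rational singularities and is Cohen--Macaulay. For a suitable integer $\ell\ge1$, the function~$\ell\phi$ defines an effective Cartier divisor~$D$ with support $Y\setminus X$ such that $-D$ is $\pi$-ample. The log canonical bundle~$\lambda$ of~$Y$ is the pullback of an ample line bundle on~$X^*$, see~\cite{Mum}. Hence $H=\lambda^b(-D)$ is ample for some $b\ge1$. We put $L=K_X^b$.

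The local sections of $\omega_Y\otimes\lambda^{k-1}(-mD)$ are the sections of~$K_X^k$ whose expansions are supported on forms~$T$ with $T>m\ell\phi$ on all rays of the fan. The rays pass through the vertices of the hulls, so this condition means that $T$ is an index with $\mu(T/0)>m\ell$. The direct image of this sheaf under~$\pi$ is therefore $\cS_{m\ell}(0)$. Its higher direct images vanish for $m\ge0$ by the relative Kawamata--Viehweg theorem. Theorem~\ref{thm:vanishing}(i) with $a=0$ and $C=2$, together with GAGA, now gives
\[
  H^j\bigl(D,\,\omega_Y\otimes\lambda^{k-1}(-mD)|_D\bigr)=0\qquad\text{for } j<r-1
\]
and all large~$m$. By Serre duality on the Cohen--Macaulay scheme~$D$, this says that $H^i(D,\lambda^{1-k}((m+1)D))=0$ for $i>n-r$.

This holds for every~$k$, and every coherent sheaf on~$D$ has a left resolution by sums of powers of~$H$. So $M=\cO_D(D)$ satisfies the hypothesis of Totaro's theorem with $q=n-r$. For $i>n-r$ and $m\ge Bt$, it follows that $H^i(Y,H^{-t}(mD))$ surjects onto $H^i(Y,H^{-t}((m+1)D))$. The direct limit of these groups is $H^i(X,L^{-t})$, and thus
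\[
  \dim H^i(X,L^{-t})\le\dim H^i\bigl(Y,(H^{-1}(BD))^t\bigr)=O(t^n).\qedhere
\]
\end{proof}

\subsection{A flat bundle and proof of the Main Theorem}\label{ssec:proof}
All sheaves are now algebraic. Put $c=\cd(X)$. On quasi-coherent sheaves, the functor $H^c(X,\,\cdot\,)$ is right exact and commutes with direct sums. Its dual is therefore representable. That is, there are a quasi-coherent sheaf $\cW\ne0$ and a linear form $\tr\colon H^c(X,\cW)\to\CC$ that induce isomorphisms
\begin{equation}\label{eq:represent}
  \Hom(\cF,\cW)\cong H^c(X,\cF)^\vee.
\end{equation}
If $p\colon X'\to X$ is a finite \'etale cover, then $p^*$ is right adjoint to~$p_*$, so $p^*\cW$ represents the corresponding functor on~$X'$. In particular, for every Hecke correspondence $p_1,p_2\colon X'\to X$ we have
\begin{equation}\label{eq:hecke}
  p_1^*\cW\cong p_2^*\cW
  \qquad\text{and}\qquad
  p_1^*L\cong p_2^*L.
\end{equation}
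By real approximation, the Hecke translates of any point are dense in~$X$.

\begin{lemma}\label{la:dmodule}
The sheaf~$\cW$ is a right $\cD_X$-module. For every nonzero $\cD_X$-submodule $\cM\subseteq\cW$, the de Rham complex of~$\cM$, placed in degrees $0,\dots,n$, has nonzero hypercohomology in degree~$n+c$.
\end{lemma}

\begin{proof}
Give $\cW\otimes_{\cO}\cD_X$ its right $\cO_X$-structure. The $\CC$-linear map $\varepsilon(w\otimes P)=P(1)w$ induces a map on cohomology. By~\eqref{eq:represent}, there is a unique $\cO_X$-linear map $\rho\colon\cW\otimes\cD_X\to\cW$ with $\tr\circ H^c(\rho)=\tr\circ H^c(\varepsilon)$. Uniqueness in~\eqref{eq:represent} gives $\rho(w\otimes1)=w$. It also gives associativity, since both relevant maps on $\cW\otimes\cD_X\otimes\cD_X$ correspond to the linear form induced by $w\otimes P\otimes Q\mapsto P(Q(1))w$.

The last map of the de Rham complex of~$\cM$ is, up to sign, the restriction $\cM\otimes T_X\to\cM$ of~$\rho$. As $c=\cd(X)$, the hypercohomology in degree $n+c$ is the cokernel of this map on~$H^c$. The form~$\tr$ is nonzero on $H^c(X,\cM)$ by~\eqref{eq:represent}. It factors through the cokernel, because $\varepsilon$ vanishes on $\cM\otimes T_X$.
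\end{proof}

\begin{lemma}\label{la:flat}
If $c>n-r$, then $\cW$ contains a nonzero $\cD_X$-submodule that is a vector bundle.
\end{lemma}

\begin{proof}
By Lemma~\ref{la:growth} and~\eqref{eq:represent},
\begin{equation}\label{eq:sections}
  \dim H^0(X,\cW\otimes L^t)=O(t^n).
\end{equation}

We first show that $\cW$ is torsion-free. Otherwise, since $L$ is ample on~$X$, there is a nonzero section of some $\cW\otimes L^t$ with support $Z\ne X$. For each Hecke correspondence, \eqref{eq:hecke} and adjunction turn it into a map $p_{2*}\cO_{X'}\to\cW\otimes L^t$. Working \'etale locally, we see that the image has support $p_2(p_1^{-1}Z)$. The bundle $p_{2*}\cO_{X'}$ is unitary flat. By the regularity bound in Lemma~\ref{la:kodaira}, its twist by~$L^{t_0}$ is globally generated for some~$t_0$ independent of the correspondence. Hence every Hecke translate of~$Z$ lies in the union of the supports of the torsion sections of $\cW\otimes L^{t+t_0}$. By~\eqref{eq:sections}, this union is a proper closed subset of~$X$, which contradicts the density of Hecke translates.

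Since $\dim H^0(X,L^t)\gg t^n$, the estimate~\eqref{eq:sections} also bounds the rank of every coherent subsheaf of~$\cW$. So the generic stalk~$\cW_\eta$ is a nonzero finite dimensional vector space over~$\CC(X)$.

Call an $\cO$-coherent $\cD$-submodule of the constant sheaf~$\cW_\eta$ on an open set a \emph{model} if it has full rank. A model exists on some dense open set. An $\cO$-coherent $\cD$-module is locally free, and applying this to the sum of two models modulo one of them shows that models are unique. They therefore glue and satisfy \'etale descent. Thus there is a largest open set that carries a model, and its formation commutes with finite \'etale covers. By~\eqref{eq:hecke}, which respects the $\cD$-module structures by their construction, the complement of this set is stable under Hecke correspondences. So it is empty, and we obtain a model~$\cM$ on~$X$. Finally, $\cM\cap\cW$ is also a model, whence $\cM\subseteq\cW$.
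\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We begin with the upper bound. If $r=1$, then $X$ is not complete, and $\cd(X)\le n-1$ by Lichtenbaum's theorem~\cite[Chapter~III]{Har}.

Let $r\ge2$ and suppose that $c>n-r$. By Lemmas~\ref{la:dmodule} and~\ref{la:flat}, there is an algebraic vector bundle with flat connection whose de Rham cohomology in degree~$n+c$ is nonzero. The boundary of the normal variety~$X^*$ has codimension at least~$2$, so every holomorphic map between algebraic vector bundles on~$X$ is algebraic. Our connection is thus the regular connection attached to its monodromy. By Deligne's comparison theorem~\cite[II.6]{Del}, the group~$\Gamma_0$ has nonzero cohomology in degree $n+c>2n-r$ with coefficients in the monodromy representation. This contradicts~\cite{BS}.

The lower bound is a standard consequence of duality, compare~\cite{FP}. By~\cite{BS}, for $\Gamma\subseteq\Gamma_0$ of finite index, $H^{2n-r}(\Gamma,\CC)$ is the space of $\Gamma$-coinvariants of the top reduced homology of the rational Tits building. The finitely many chambers of an apartment are pairwise inequivalent under a sufficiently small principal congruence subgroup~$\Gamma$. The class of this apartment is then nonzero in the coinvariants. By the Hodge--de Rham spectral sequence, $H^q(\Gamma\backslash\DD,\Omega^p)\ne0$ for some $p\le n$ with $p+q=2n-r$. Hence $\cd(X)\ge n-r$.
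\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:formal}]
By~\cite[Theorem~III.3.4]{Har}, we have $\cd(X)<n-s$ if and only if, for all vector bundles on~$Y$, restriction to~$\widehat Y$ is bijective in degrees less than~$s$ and injective in degree~$s$. By Theorem~\ref{thm:main}, this holds for $s=r-1$ and fails for $s=r$.
\end{proof}

\end{document}
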